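\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\udiv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\muN}{\mu^{\otimes N}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp Uniform-in-Time Propagation of Chaos\\ for the 2D Log Gas on the Whole Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

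\begin{document}
\maketitle

\begin{abstract}
We study $N$ Brownian particles in the plane with repulsive Coulomb interaction and no confinement, at an arbitrary fixed temperature. For independent initial positions, the relative entropy between the law of $k$ particles and the tensorized mean-field law is at most $Ck^2/N^2$ for all times and all $k\le N$. A matching lower bound holds for $t\ge1$. The only assumption on the initial density is a Gaussian upper bound. The proof first propagates a R\'enyi divergence of the full joint law, which also removes the time growth from the estimate of Cai, Feng, Gong and Wang. The resulting concentration then closes a BBGKY hierarchy of modulated free energies without any smallness condition.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $\beta>0$ and $N\ge2$. The two-dimensional log gas is the system
\begin{equation}\label{eq:sde}
\ud X^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\ud t+\sqrt{\frac2\beta}\ud B^i_t,\qquad K=-\nabla g,\quad g(x)=-\frac1{2\pi}\log|x|,
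\end{equation}
driven by independent planar Brownian motions. From distinct initial positions it has a unique global strong solution, and the particles never collide \cite{LY}. We write $\rho_N(t)$ for its law and $\rho_{N,k}(t)$ for the law of the first $k$ particles. The mean-field limit is the Poisson--Nernst--Planck equation
\begin{equation}\label{eq:pde}
\partial_t\bar\rho+\udiv(\bar\rho\,K*\bar\rho)=\frac1\beta\Delta\bar\rho ,
\end{equation}
which is globally well posed for probability densities in $L^1\cap L^\infty$ \cite[Section 2.1]{CFGW}. Our aim is to determine the size of the relative entropy between $\rho_{N,k}(t)$ and $\bar\rho_t^{\otimes k}$ as a function of $k$ and $N$, on the whole time axis.

\subsection{Modulated Free Energy}

Let $H(\nu|\pi)=\int\log\frac{\ud\nu}{\ud\pi}\ud\nu$. The normalized relative entropy and the modulated free energy of \cite{BJW} are
\[
\mathcal H_N(t)=\frac1NH(\rho_N(t)|\bar\rho_t^{\otimes N}),\qquad
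E_N(t)=\mathcal H_N(t)+\frac\beta2\,\E\iint_{x\ne y}g(x-y)\ud\Big(\frac1N\sum_i\delta_{X^i_t}-\bar\rho_t\Big)^{\otimes2}.
\]
Cai, Feng, Gong and Wang \cite[Theorem 1.1]{CFGW} proved that, for small $\epsilon>0$,
\begin{equation}\label{eq:old}
\mathcal H_N(t)\le Ce^{Ct^\epsilon/\epsilon}\Big(E_N(0)+\frac1N\Big).
\end{equation}
They assume that $\bar\rho_0\in W^{2,1}\cap W^{2,\infty}$, that $|\nabla^j\log\bar\rho_0|\lesssim1+|x|^j$ for $j=1,2$, and that
\begin{equation}\label{eq:G}
\bar\rho_0(x)\le C_0\exp(-|x|^2/C_0).
\end{equation}
They expected the optimal growth in time to be polynomial. For $k$ particles and independent data, \eqref{eq:old} gives a bound of order $k/N$.

Up to constants, $NE_N$ is the entropy of $\rho_N$ relative to a modulated Gibbs measure. We use this measure in two further ways. We propagate an $L^p$ norm of the relative density instead of its entropy, and we modulate every marginal $\rho_{N,k}$ by the interaction among its own $k$ particles.

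\subsection{Main Results}

Throughout, $\bar\rho_0$ is a probability density satisfying \eqref{eq:G}. It may be discontinuous and may vanish on open sets. Constants $c,C>0$ depend only on $\beta$ and $C_0$, unless indicated otherwise.

\begin{theorem}[Uniform Global Estimate]\label{thm:global}
There is $p=p(\beta,C_0)>1$ such that, if $\rho_N(0)=\bar\rho_0^{\otimes N}$, then
\begin{equation}\label{eq:renyi}
\sup_{t\ge0}\int_{\R^{2N}}\Big(\frac{\rho_N(t)}{\bar\rho_t^{\otimes N}}\Big)^p\ud\bar\rho_t^{\otimes N}\le C.
\end{equation}
For an arbitrary initial density $\rho_N(0)$,
\begin{equation}\label{eq:global}
\sup_{t\ge0}\mathcal H_N(t)\le C\Big(\mathcal H_N(0)+\frac1N\Big).
\end{equation}
The same bound holds with the positive part of $E_N(0)$ in place of $\mathcal H_N(0)$.
\end{theorem}

\begin{theorem}[Sharp Local Estimate]\label{thm:local}
If $\rho_N(0)=\bar\rho_0^{\otimes N}$, then for all $t\ge0$ and $1\le k\le N$,
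\begin{equation}\label{eq:local}
c\Big(\frac t{1+t}\Big)^2\frac{k^2}{N^2}\le H\big(\rho_{N,k}(t)\,\big|\,\bar\rho_t^{\otimes k}\big)\le C\,\frac{k^2}{N^2}.
\end{equation}
\end{theorem}

\begin{remark}
By Pinsker's inequality, $\|\rho_{N,k}(t)-\bar\rho_t^{\otimes k}\|_{L^1}\le Ck/N$ for all $t$. The case $k=N$ of \eqref{eq:local} shows that the term $1/N$ in \eqref{eq:global} is optimal. We do not know whether \eqref{eq:G} can be weakened to boundedness and a polynomial moment.
\end{remark}

\begin{remark}
The estimate \eqref{eq:old} is stated for entropy solutions of the Liouville equation. These are laws of \eqref{eq:sde}. Indeed, the scalar product of the drift with $(x_1,\dots,x_N)$ is the constant $(N-1)/4\pi$. The superposition principle of \cite{BRS} therefore represents any weakly continuous probability solution by a weak solution of \eqref{eq:sde}. The latter coincides with the strong solution up to the first collision, hence forever.
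\end{remark}

\subsection{Related Literature}

\emph{Global estimates.} The modulated free energy \cite{BJW} combines the entropy method of Jabin--Wang \cite{JW} with Serfaty's modulated energy \cite{Ser}. Uniform-in-time bounds on the torus are in \cite{CRS}. Whole-space bounds based on logarithmic derivatives of the limit density begin with Feng--Wang \cite{FW}.

The closest predecessor of Theorem \ref{thm:global}, apart from \cite{CFGW}, is the work of Rosenzweig--Serfaty \cite{RS}. They introduced self-similar variables for this problem and showed that uniform-in-time propagation of chaos follows if the Hessian of the logarithm of the ratio between the rescaled solution and its equilibrium belongs to $L^1_tL^\infty_x$. Monmarch\'e--Ren--Wang \cite{MRW} prove Hessian bounds of this type for confined log and Riesz flows, under regularity assumptions on the initial logarithmic ratio. We use the change of variables of \cite{RS}, but \eqref{eq:G} does not give such a bound, and we work with weighted estimates. The uniform bound on the modulated partition function is due to Delgadino--Gvalani \cite{DG}; see \cite{DGR,WZ} for extensions and dynamical applications. These methods give the rate $k/N$ for marginals.

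\emph{Local estimates.} The rate $k^2/N^2$ and the entropy hierarchy are due to Lacker \cite{La}. Lacker--Le Flem \cite{LL} obtain it uniformly in time for weak interactions. S.~Wang \cite{Wa} treats $W^{-1,\infty}$ kernels, including the vortex model, at high temperature or for short times; our weighted summation of the hierarchy follows his. Duerinckx--Jabin \cite{DJ} estimate correlations for square-integrable forces, a class which excludes $K$. Divergences stronger than entropy are considered in \cite{HR} for bounded forces and in \cite{Zh} at equilibrium. Sharp results for Gibbs measures are in \cite{RW}, and are announced in \cite{DGR} for log and Riesz gases. We are not aware of an earlier proof of the upper bound in \eqref{eq:local} for the Coulomb dynamics, even on a bounded time interval.

\emph{Other borrowed ideas.} Gibbs weights in a BBGKY hierarchy appear in \cite{BJS}, and the modulated Gibbs measure in \cite{RS2}. A time-dependent Lebesgue exponent is the device of Gross \cite{Gr}. Lemma \ref{lem:lsi} is a perturbative counterpart, for a moving background, of Rosenzweig's inequality for weighted planar Gaussians \cite{Ro}. Lemma \ref{lem:var} uses the mutual information bound of Russo--Zou \cite{RZ}.

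\subsection{Structure of the Article}

Section \ref{sec:apriori} introduces self-similar variables and collects estimates on the limit equation. Section \ref{sec:log} bounds the logarithmic derivatives of its solution. Theorem \ref{thm:global} is proved in Section \ref{sec:global} and Theorem \ref{thm:local} in Section \ref{sec:local}. Two computations based on Girsanov's theorem are left to the Appendix.

\section{\textit{A Priori} Regularity Estimates}\label{sec:apriori}

\subsection{Self-Similar Variables and Basic Tools}

With $T=\beta C_0/2$, take $\frac12\log(1+t/T)$ and $x\sqrt{\beta/(2(t+T))}$ as the new time and space variables. We call them $(t,x)$ again until Section \ref{sec:lower}. Relative entropies and the integral in \eqref{eq:renyi} are unchanged. Writing $\g=\beta g$, the particles now have drift $-x_i-\frac1N\sum_{j\ne i}\nabla\g(x_i-x_j)$ and noise $\sqrt2\ud B^i$. The limit density $\mu=\mu_t$ satisfies $\mu_0\le C_0^2e^{-|x|^2}$ and
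\begin{equation}\label{eq:mu}
\partial_t\mu=\udiv(\mu w)=\Delta\mu+b\cdot\nabla\mu+(2-\beta\mu)\mu,\qquad b=x+\nabla\g*\mu,\quad w=\nabla\log\mu+b.
\end{equation}
Put $\delta=\min(t,1)$ and $\jp x=(1+|x|^2)^{1/2}$. For $0\le\ell\le1$ let
\[
\g_\ell(x)=-\frac\beta{4\pi}\log(\ell^2+|x|^2)=\frac\beta{4\pi}\int_0^\infty\big(e^{-s(\ell^2+|x|^2)}-e^{-s}\big)\frac{\ud s}s .
\]
This kernel is positive definite on measures of zero mass, and $|\nabla\g_\ell|\le C/|x|$. For $\ell>0$ we have $-C\ell^{-2}\le\Delta\g_\ell\le0$, and $\nabla\g_\ell$ has an integrable Fourier transform.

We use the Gibbs inequality $\int\psi\ud\nu\le H(\nu|\pi)+\log\int e^\psi\ud\pi$ and the weighted Pinsker inequalities \cite{BV}: for $\psi\ge0$ and $H=H(\nu|\pi)$,
\begin{equation}\label{eq:pinsker}
\|\psi(\nu-\pi)\|_1^2\le2\Big(1+\log\int e^{\psi^2}\ud\pi\Big)H,\qquad
\|\psi(\nu-\pi)\|_1\le\Big(\frac32+\log\int e^{2\psi}\ud\pi\Big)\big(\sqrt H+H\big).
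\end{equation}
By Jensen's inequality under the measure weighted by $Y$,
\begin{equation}\label{eq:tilt}
\E[Y\xi]\le\E Y\,\log\frac{A\,\E e^\xi}{\E Y}\qquad\text{if }0\le Y\le A.
\end{equation}
We say that $\pi$ satisfies an LSI if $H(\nu|\pi)\le C\int|\nabla\log(\nu/\pi)|^2\ud\nu$ for all $\nu$. For the Bakry--\'Emery criterion, the Holley--Stroock and Rothaus lemmas, and Cheeger's inequality we refer to \cite{BGL}.

The next lemma is the argument of \cite{Ch,NWS}.

\begin{lemma}\label{lem:sandwich}
Suppose that $\pi$ satisfies an LSI and that $\Phi=\g_\ell*(\nu-\pi)$ has oscillation at most $C$. Then
\[
\mathcal G_\ell(\nu|\pi):=H(\nu|\pi)+\frac12\int\Phi\ud(\nu-\pi)\le C\int\Big|\nabla\log\frac\nu\pi+\nabla\Phi\Big|^2\ud\nu.
\]
\end{lemma}
\begin{proof}
The probability measure $\pi'\propto e^{-\Phi}\pi$ satisfies an LSI by Holley--Stroock. By Jensen's inequality and positive definiteness, $H(\nu|\pi')\ge H(\nu|\pi)+\int\Phi\ud(\nu-\pi)\ge\mathcal G_\ell(\nu|\pi)$.
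\end{proof}

\subsection{Long Time Behavior}

The maximum principle in \eqref{eq:mu} gives $\mu\le\max(\|\mu_0\|_\infty,2/\beta)$, so $|\nabla\g*\mu|\le C$. Thus $\mu_t$ is the law of an Ornstein--Uhlenbeck process with an additional bounded drift, and its moments are bounded uniformly in time. Moreover, for $j\ge0$ and $0\le\ell\le1$,
\begin{equation}\label{eq:basic}
\|\nabla^j\mu_t\|_{L^1\cap L^\infty}\le C_j\delta^{-j/2},\qquad \Big|\g_\ell*\mu_t+\frac\beta{2\pi}\log\jp x\Big|\le C.
\end{equation}
The first bound is the usual parabolic smoothing. It follows by restarting the autonomous equation \eqref{eq:mu} at time $t-\delta$, returning to \eqref{eq:pde}, and using Duhamel's formula inductively with $\|K*\psi\|_\infty\le C\|\psi\|_{L^1\cap L^\infty}$. The second follows from the $L^\infty$ and moment bounds.

Let $\mu_\infty=e^{-V}$ be the thermal equilibrium measure \cite[Section 2.5]{SerL}. It is the unique minimizer of the free energy, hence radial, and $V=|x|^2/2+\g*\mu_\infty+\mathrm{const}$. In particular it is a Schwartz function. Convergence to $\mu_\infty$ is classical, but we need the following form.

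\begin{lemma}[Convergence to Equilibrium]\label{lem:conv}
There is $\kappa>0$ with $\nabla^2V\ge\kappa I$. The functions $r=\g*\partial_t\mu$ and $v=\mu\exp(|x|^2/2+\g*\mu)$ satisfy
\[
\|r_t\|_{C^2}+\|b_t-\nabla V\|_{C^2}\le Ce^{-ct}\quad(t\ge1),\qquad v_t\le C\quad(t\ge0).
\]
\end{lemma}
\begin{proof}
We have $\Delta V=2-\beta e^{-V}$. Evaluating at a minimum of $V$ and using the strong maximum principle, we get $\kappa:=1-\frac\beta2\max\mu_\infty>0$. Let $m(s)$ be the average of $\mu_\infty$ on the disc of radius $s$. Then $V'(s)/s=1-\frac\beta2m(s)\ge\kappa$. So $\mu_\infty$ is radially decreasing, $m\ge\mu_\infty$, and $V''=1-\beta\mu_\infty+\frac\beta2m\ge\kappa$.

Hence $\mu_\infty$ satisfies an LSI. Since $\frac{\ud}{\ud t}\mathcal G_0(\mu_t|\mu_\infty)=-\int|w|^2\ud\mu_t$, Lemma \ref{lem:sandwich} and \eqref{eq:basic} give $\|\mu_t-\mu_\infty\|_1\le Ce^{-ct}$. Interpolation with the derivative and moment bounds gives exponential decay of each Schwartz seminorm of $\mu_t-\mu_\infty$ for $t\ge1$. The first estimate follows, because $r=\nabla\g*(\nabla\mu+\mu b)$ and $\nabla\mu_\infty+\mu_\infty\nabla V=0$.

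The Feynman--Kac formula for \eqref{eq:mu} gives $\mu_t(x)\le e^{2t}\E\mu_0(e^tx+G+O(e^t))$, where $G$ is centered Gaussian with covariance $(e^{2t}-1)I$. Therefore
\[
\mu_t(x)\le C_t\,\E e^{-\frac34|e^tx+G|^2}\le C_te^{-|x|^2/2},
\]
and $v$ is bounded on bounded time intervals. Finally,
\begin{equation}\label{eq:v}
\partial_tv=\Delta v-b\cdot\nabla v+rv,
\end{equation}
so $v_t\le\|v_1\|_\infty\exp\int_1^\infty\|r_s\|_\infty\ud s$ for $t\ge1$.
\end{proof}

We can thus fix $A$ such that $\mu_t\le Ae^{-1-|x|^2/3}$ for all $t$. Set $L=\log(A/\mu)$. Then
\begin{equation}\label{eq:L}
L\ge1+|x|^2/3,\qquad \mu e^{L/2}\le Ce^{-|x|^2/6}.
\end{equation}

\section{Logarithmic Growth Estimates}\label{sec:log}

\subsection{Gradient and Hessian Estimates}

We start from an estimate of Hamilton type \cite{Ha}, proved in the Appendix.

\begin{lemma}\label{lem:ham}
Let $0<u\le A/e$ solve $\partial_tu=\Delta u+a\cdot\nabla u+\psi u$ on $[t-\delta,t]\times\R^d$, with $0<\delta\le1$. Suppose that all spatial derivatives of $a$ and $\psi$ of positive order are bounded, and that $|\psi|+\delta^{j/2}(|\nabla^ja|+|\nabla^j\psi|)\le M$ for $j=1,2$. Then
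\[
|\nabla^ju_t|\le C_{M,d}\,u_t\big(\delta^{-1}\log(A/u_t)\big)^{j/2},\qquad j=1,2.
\]
\end{lemma}

\begin{proposition}[Logarithmic Estimates]\label{prop:log}
For $j=1,2$ and $t>0$, $|\nabla^j\log\mu|\le C(L/\delta)^{j/2}$. For $t\ge1$,
\[
L\le C\jp x^2,\qquad|w|\le Ce^{-ct}\jp x,\qquad|\nabla w|\le Ce^{-ct}\jp x^2.
\]
\end{proposition}
\begin{proof}
The first claim is Lemma \ref{lem:ham} for \eqref{eq:mu} on $[t-\delta/2,t]$. It shows that $\sqrt L$ is $C\delta^{-1/2}$-Lipschitz. Since $\mu_t\ge c$ somewhere in a fixed ball, $L\le C\jp x^2$ for $t\ge1$. For these times we thus have $v\ge e^{-C\jp x^2}$ and $|\nabla^jv|\le C\jp x^jv$.

It remains to consider large $t$, for which $\nabla b\ge\frac\kappa2I$ on $[s,t]$, where $s=t/2$. By \eqref{eq:v},
\[
v_t(x)=\E\Big[v_s(Z_s)\exp\int_0^sr_{t-\tau}(Z_\tau)\ud\tau\Big],\qquad\ud Z_\tau=-b_{t-\tau}(Z_\tau)\ud\tau+\sqrt2\ud B_\tau,\quad Z_0=x.
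\]
The first two derivatives of $Z_\tau$ in $x$ are bounded by $Ce^{-\kappa\tau/2}$. With the decay of $r$ this gives
\[
|\nabla^jv_t(x)|\le Ce^{-ct}\,\E[\jp{Z_s}^jv_s(Z_s)],\qquad j=1,2.
\]
Now $|Z_s|\le|x|+C+|G|$ with $G$ Gaussian of variance at most one in each coordinate. Also $v_s\le C$, and $\E v_s(Z_s)$ is comparable to $v_t(x)\ge e^{-C\jp x^2}$. By \eqref{eq:tilt} with $\xi=|G|^2/4$, the last expectation is at most $C\jp x^jv_t(x)$. Since $w=\nabla\log v$, the proof is complete.
\end{proof}

\subsection{A Logarithmic Sobolev Inequality}

For a function $m$ on $\R^2$ and $\ell>0$ define
\[
[m]=\sup_z\int\frac{|m(y)|}{|y-z|}\ud y,\qquad[m]_\ell=\sup_z\int\frac{\ell^2\,|m(y)|}{|y-z|(\ell^2+|y-z|^2)}\ud y.
\]
The second kernel is the divergence of $\ell\arctan(|x|/\ell)\,x/|x|^2$ at $x=y-z$. This vector field is bounded by $\theta_\ell(x)=\min(1,2\ell/|x|)$. Hence
\begin{equation}\label{eq:hardy}
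[m]_\ell\le\sup_z\int\theta_\ell(y-z)|\nabla m(y)|\ud y,\qquad[m]\le\|\nabla m\|_1,\qquad[m]_\ell\le[m]\le[m]_\ell+\frac{\|m\|_1}{2\ell}.
\end{equation}

\begin{lemma}\label{lem:lsi}
There are $t_0\ge1$ and $\sigma_0>0$ with the following property. Let $\omega$ be a nonnegative measure of mass at most $\sigma_0$, and let $U$ be a smooth function with
\[
|\nabla U(y)|\le\int\frac{\omega(\ud z)}{|y-z|},\qquad-C\le U(y)\le C\jp y+\int\frac{\omega(\ud z)}{|y-z|}.
\]
For $t\ge t_0$ let $q\propto\mu_te^{-U}$ be a probability density. Then every smooth probability density $\nu$, with $J=\int|\nabla\log(\nu/q)|^2\ud\nu$, satisfies
\[
H(\nu|q)+[\nu-q]^2\le CJ.
\]
\end{lemma}
\begin{proof}
By approximation we may assume rapid decay of all functions and their gradients. Multiply $\nabla|m|+|m|\nabla V$ by $x/\jp x$, integrate, and use $x\cdot\nabla V\ge\kappa|x|^2$. This gives
\[
\|\jp xm\|_1+\|\nabla m\|_1\le C\big(\|\nabla m+m\nabla V\|_1+\|m\|_1\big).
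\]
By Cheeger's inequality for the uniformly log-concave measure $\mu_\infty$, we can replace $\|m\|_1$ by $|\int m|$. Next, $\nabla\log q+\nabla V=w-(b-\nabla V)-\nabla U$, so by \eqref{eq:hardy}
\[
\|m(\nabla\log q+\nabla V)\|_1\le Ce^{-ct}\|\jp xm\|_1+\sigma_0\|\nabla m\|_1.
\]
For large $t_0$ and small $\sigma_0$ this error is absorbed, and
\begin{equation}\label{eq:cheeger}
\|\jp xm\|_1+\|\nabla m\|_1\le C\Big(\|q\nabla(m/q)\|_1+\Big|\int m\Big|\Big).
\end{equation}
Taking $m=\nu-q$ gives $[\nu-q]\le C\sqrt J$. The inequality \eqref{eq:cheeger} also contains Cheeger's inequality for $q$, hence Poincar\'e's. Taking $m=\nu$ and $m=\jp x\nu$ gives $\|\nabla\nu\|_1^2+\int\jp x^2\ud\nu\le C(1+J)$. Since $\|\nu\|_2+[\nu]\le C\|\nabla\nu\|_1$,
\[
H(\nu|q)\le\log\|\nu\|_2^2+\int(L+U)\ud\nu+C\le C(1+J).
\]
By Rothaus' lemma, this defective LSI and Poincar\'e's inequality imply the LSI.
\end{proof}

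\section{Proof of the Global Estimate}\label{sec:global}

\subsection{Time Evolution of the Modulated Densities}

For a kernel $a(x,y)$, with all integrals taken against $\mu=\mu_t$, set
\[
\tilde a(x,y)=a(x,y)-\int a(x,\cdot)-\int a(\cdot,y)+\iint a,\qquad\hat a(x)=\int a(x,\cdot)-\iint a.
\]
For symmetric $a$ define
\[
\mathcal U_k[a]=\frac1{2N}\sum_{1\le i\ne j\le k}\tilde a(x_i,x_j)-\frac1N\sum_{i\le k}\hat a(x_i).
\]
Fix $0<\eps\le N^{-2}$ and put
\[
W_k=\mathcal U_k[\g_\eps(x-y)],\qquad R_k=\mathcal U_k[\varphi],\qquad\varphi(x,y)=-(w(x)-w(y))\cdot\nabla\g_\eps(x-y).
\]
Note that $\nabla_iW_k=\frac1N\sum_{j\le k,\,j\ne i}\nabla\g_\eps(x_i-x_j)-\frac kN\nabla\g_\eps*\mu(x_i)$. We work with the regularized system
\begin{equation}\label{eq:reg}
\ud X^i=-\big(b(X^i)+\nabla_iW_N(X)\big)\ud t+\sqrt2\ud B^i,\qquad X_0\sim\mu_0^{\otimes N}.
\end{equation}
As $\eps\to0$ its drift converges to the true one, locally uniformly away from collisions. Since the true particles do not collide, the paths converge almost surely. By lower semicontinuity, it suffices to prove \eqref{eq:renyi} and the upper bound in \eqref{eq:local} for \eqref{eq:reg}, uniformly in $\eps$.

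Let $\rho_k$ be the law of the first $k$ particles of \eqref{eq:reg}. Let $\nu_k$ be the conditional density of $X^{k+1}$ given $(X^1,\dots,X^k)$, with $\nu_0=\rho_1$. Define
\[
f_k=\rho_k/\mu^{\otimes k},\qquad Q_k=e^{-W_k}\mu^{\otimes k},\qquad h_k=\rho_k/Q_k.
\]
We do not normalize $Q_k$. Fix $\eps$, $N$ and a compact time interval in $(0,\infty)$. There the Feynman--Kac formula and Lemma \ref{lem:ham} give Gaussian upper and lower bounds for $\rho_N$, and polynomial bounds for its first two logarithmic derivatives. Since $\nabla W_N$ is bounded, Girsanov's theorem shows that $f_N$ has moments of all orders. These facts justify the computations below.

\begin{lemma}\label{lem:evol}
Let $\mathsf b_i=\frac{N-k}N\nabla\g_\eps*(\nu_k-\mu)(x_i)$, with $\mathsf b_i=0$ if $k=N$. For $\Psi(h)=h\log h$ or $\Psi(h)=h^p$,
\[
\frac{\ud}{\ud t}\int\Psi(h_k)\ud Q_k=\int\big(h_k\Psi'(h_k)-\Psi(h_k)\big)R_k\ud Q_k-\sum_{i\le k}\int\Psi''(h_k)\nabla_ih_k\cdot(\nabla_ih_k+h_k\mathsf b_i)\ud Q_k.
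\]
\end{lemma}
\begin{proof}
Let $\mathrm D=\partial_t-\sum_iw(x_i)\cdot\nabla_i$. Since $\partial_t\mu=\udiv(\mu w)$, the operator $\mathrm D$ commutes with integration of a variable against $\mu$. Thus $\mathrm DW_k=R_k$, and $\partial_tQ_k-\sum_i\udiv_i(Q_kw(x_i))=-R_kQ_k$. Integrating the Liouville equation of \eqref{eq:reg} in the last $N-k$ variables gives
\begin{equation}\label{eq:bbgky}
\partial_t\rho_k=\sum_{i\le k}\udiv_i\Big(\rho_k\big(w(x_i)+\nabla_i\log h_k+\mathsf b_i\big)\Big).
\end{equation}
Hence $Q_k\mathrm Dh_k=R_kh_kQ_k+\sum_i\udiv_i(Q_k(\nabla_ih_k+h_k\mathsf b_i))$. Multiply by $\Psi'(h_k)$ and integrate by parts.
\end{proof}

\subsection{Large Deviation Estimates}

We need a one-sided and localized version of \cite[Theorem 4]{JW}. In what follows $\|\cdot\|_4$ is the norm of $L^4(\mu)$.

\begin{lemma}\label{lem:ld}
Suppose $\sup_y\|\tilde a(\cdot,y)\|_4\le\alpha$. For $\Gamma\subset\{1,\dots,N\}$ put $a_\Gamma=\frac1N\sum_{j\in\Gamma}\tilde a(\cdot,x_j)$. Then, with absolute constants,
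\begin{equation}\label{eq:mcd}
\int\exp\Big(\frac{cN^2\|a_\Gamma\|_4^2}{\alpha^2|\Gamma|}\Big)\ud\muN\le C\qquad(\Gamma\ne\emptyset).
\end{equation}
If $\int e^{(a_\Gamma)_+/\alpha}\ud\mu\le M$ for all $\Gamma$ and all configurations in a set $\Omega$, then
\[
\int_\Omega\exp\Big(\frac{s}{N}\sum_{i\ne j}\tilde a(x_i,x_j)\Big)\ud\muN\le C\qquad\text{for }0\le s\le c_M/\alpha.
\]
\end{lemma}
\begin{proof}
By centering, $\int\|Na_\Gamma\|_4^4\ud\muN\le3\alpha^4|\Gamma|^2$. Changing one $x_j$ changes $\|Na_\Gamma\|_4$ by at most $2\alpha$. McDiarmid's inequality gives \eqref{eq:mcd}.

Next, $\frac1N\sum_{i\ne j}\tilde a(x_i,x_j)$ is the average of $4\sum_{i\notin\Gamma}a_\Gamma(x_i)$ over all $\Gamma$. By Jensen's inequality it suffices to treat one $\Gamma$. Enlarge $\Omega$ to the set where the hypothesis holds for this $\Gamma$; that set depends only on $(x_j)_{j\in\Gamma}$. On it, for $8s\alpha\le1$, the inequality $e^z\le1+z+\frac12z^2e^{z_+}$ gives
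\[
\int e^{4sa_\Gamma}\ud\mu\le1+8\sqrt Ms^2\|a_\Gamma\|_4^2.
\]
Integrate first in the variables outside $\Gamma$, and then apply \eqref{eq:mcd}.
\end{proof}

By \eqref{eq:basic}, $\tilde\g_\ell(x,y)=\frac\beta{4\pi}\log\frac{\jp x^2\jp y^2}{\ell^2+|x-y|^2}+O(1)$ and $\hat\g_\ell=-\frac\beta{2\pi}\log\jp x+O(1)$. In particular,
\begin{equation}\label{eq:gtilde}
-C\le\tilde\g_\eps(x,y)\le C\Big(1+\log\jp x+\log_+\frac1{|x-y|}\Big),\qquad\sup_y\int e^{c|\tilde\g_\eps(x,y)|}\mu(\ud x)\le C.
\end{equation}
The following bound is essentially that of \cite{DG}. We include a proof to have uniformity in $\eps$ and $t$.

\begin{lemma}[Partition Function]\label{lem:part}
We have $\int e^{c|W_N|}\ud\muN\le C$, and $\int e^{-sW_N}\ud\muN\le C_s$ for every $s>0$.
\end{lemma}
\begin{proof}
By Jensen's inequality, the average $\frac1N\sum_i\log\jp{x_i}$ has bounded exponential moments of all orders. This handles the one-body term of $W_N$. The first claim now follows from Lemma \ref{lem:ld} for $\pm\g_\eps$ and \eqref{eq:gtilde}.

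For the second, split $\g_\eps=\g_\ell+(\g_\eps-\g_\ell)$ with $\ell=\max(\ell_s,\eps)$ and $\ell_s$ small. Positive definiteness gives
\[
\frac1N\sum_{i\ne j}\tilde\g_\ell(x_i,x_j)\ge-\frac1N\sum_i\tilde\g_\ell(x_i,x_i)\ge-C_s-\frac CN\sum_i\log\jp{x_i}.
\]
The kernel $a=\g_\ell-\g_\eps$ is nonpositive and has $L^4(\ud x)$ norm at most $C\ell_s^{1/2}$. So $\tilde a\le C\ell_s^{1/2}$, and Lemma \ref{lem:ld} applies with $\alpha=C\ell_s^{1/2}$ and $M=e$. Choose $\ell_s$ with $c_M/\alpha\ge2s$ and use H\"older's inequality.
\end{proof}

We turn to $R_N$. Proposition \ref{prop:log} implies
\begin{equation}\label{eq:phi}
|\varphi(x,y)|\le C\delta^{-1}e^{-ct}\min(L(x),L(y)).
\end{equation}
Indeed, for $|x-y|\le\sqrt\delta$ we use the bound on $\nabla w$. For $|x-y|\ge\sqrt\delta$ we use the bound on $w$ and the Lipschitz continuity of $\sqrt L$.

The factor $\delta^{-1}$ is not integrable at $t=0$. To improve it we discard crowded configurations. Let $t_N=N^{-6}$, and let $\Theta$ be a large constant. For $t_N\le t\le1$, tile $\R^2$ by squares of side $t^{1/3}$. Let $\Omega_t$ be the set of configurations with at most $\Theta Nt^{1/6}$ points in each square. For $t>1$ let $\Omega_t=\R^{2N}$. Finally put $\lambda(t)=t^{-5/6}e^{-c_0t}$, with $c_0>0$ small.

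\begin{lemma}[Commutator]\label{lem:comm}
For $t\ge t_N$ we have $|\hat\varphi|\le C\lambda L$ and $\int_{\Omega_t}e^{c_\Theta|R_N|/\lambda}\ud\muN\le C$. If $\Theta$ is large and $t_N\le t\le1$, then
\begin{equation}\label{eq:crowd}
\muN(\Omega_t^c)\le t^{\Theta/4}\exp(-\Theta Nt^{1/6}/4).
\end{equation}
\end{lemma}
\begin{proof}
For $t>1$, use \eqref{eq:phi}, \eqref{eq:L} and Lemma \ref{lem:ld}. For $t\le1$ let $\ell=t^{1/3}$. The kernel $\varphi$ is the symmetrization of
\[
a(x,y)=\varphi(x,y)\one_{|x-y|\le\ell}-2w(x)\cdot\nabla\g_\eps(x-y)\one_{|x-y|>\ell},
\]
and $|a(x,y)|\le CL(x)(t^{-1}\one_{|x-y|\le\ell}+t^{-5/6})$. Using \eqref{eq:L}, we find that $\tilde a$ obeys the same bound, that $|\hat\varphi|\le Ct^{-5/6}L$, and that $\|\tilde a(\cdot,y)\|_4\le Ct^{-5/6}$. A disc of radius $\ell$ meets at most nine squares, so $|a_\Gamma|\le C\Theta t^{-5/6}L$ on $\Omega_t$. Apply Lemma \ref{lem:ld} to $\pm a$, and Jensen's inequality to the one-body term.

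Let $m$ be the least integer exceeding $\Theta Nt^{1/6}\ge\Theta$. A union bound over the squares $S$ gives
\[
\muN(\Omega_t^c)\le\sum_S\binom Nm\mu(S)^m\le\frac e{\Theta t^{1/6}}\Big(\frac{Ct^{1/2}}\Theta\Big)^{m-1}\le(t/e)^{m/4}.\qedhere
\]
\end{proof}

On $\Omega_t^c$ a crude estimate will be enough. It is proved in the Appendix.

\begin{lemma}[Short Times]\label{lem:crude}
There is $\gamma>0$ such that $\int f_N^{1+\gamma}\ud\muN\le\exp(CN\max(t,t_N)^{1/3})$ for $t\le1$.
\end{lemma}

\subsection{Control of the R\'enyi Divergence}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Write $h=h_N$, $Q=Q_N$ and $R=R_N$. Define $s$ by $3/s=1-\frac{1+\gamma/2}{1+\gamma}$. Choose $p_0\in(1,1+\gamma/2]$ so that $e^{(p_0-1)|W_N|}$ is bounded in $L^s(\muN)$, using Lemma \ref{lem:part}.

Let $1\le p\le p_0$ and $t_N\le t\le1$. We have $h^pQ=f_N^pe^{(p-1)W_N}\muN$, and $\|R\|_{L^s(\muN)}\le CN/t$ by \eqref{eq:phi}. H\"older's inequality, Lemma \ref{lem:crude} and \eqref{eq:crowd} give
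\begin{equation}\label{eq:bad}
\int_{\Omega_t^c}|R|h^p\ud Q\le Ce^{CNt^{1/3}}\,\frac Nt\,t^{\Theta/4s}e^{-\Theta Nt^{1/6}/4s}\le C,
\end{equation}
once $\Theta$ is fixed large enough. Here we used $N\le t^{-1/6}e^{Nt^{1/6}}$. In the same way, $\int h^{p_0}\ud Q\le C$ at time $t_N$.

By Lemmas \ref{lem:part} and \ref{lem:comm}, there is $C_1$ with $\int\exp(R\one_{\Omega_t}/C_1\lambda)\ud Q\le C$. Let $p(t)$ solve
\[
p'=-C_1\lambda\,p(p-1),\qquad p(t_N)=p_0.
\]
Then $1-1/p=(1-1/p_0)\exp(-C_1\int_{t_N}^t\lambda)$. Since $\lambda\in L^1(0,\infty)$, we have $p(t)\ge p_*>1$ uniformly in $t$ and $N$.

Put $Z=\int h^p\ud Q$ and $\pi=h^pQ/Z$. By H\"older's inequality, $Z\ge(\int\ud Q)^{1-p}\ge c$. The Gibbs inequality gives
\[
\int R\one_{\Omega_t}\ud\pi\le C_1\lambda\Big(p\int\log h\ud\pi-\log Z+C\Big).
\]
By Lemma \ref{lem:evol} and \eqref{eq:bad},
\[
(\log Z)'\le p'\int\log h\ud\pi+(p-1)\int R\ud\pi\le C\lambda,
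\]
because the terms containing $\log h$ cancel. Thus $Z\le C$ for all $t\ge t_N$. With $p_1=(1+p_*)/2$,
\[
\int f_N^{p_1}\ud\muN\le Z^{p_1/p}\Big(\int\exp\Big(-\frac{p_1(p-1)}{p-p_1}W_N\Big)\ud\muN\Big)^{1-p_1/p}\le C
\]
by Lemma \ref{lem:part}. Lemma \ref{lem:crude} covers $t\le t_N$. This proves \eqref{eq:renyi} with exponent $p_1$.

Now let $P_t$ be the law of the unregularized system with arbitrary initial density. Let $P^*_t=f\mu_t^{\otimes N}$ be its law with independent data. The Gibbs inequality gives
\[
H(P_t|\mu_t^{\otimes N})=H(P_t|P_t^*)+\int\log f\ud P_t\le\frac{p_1}{p_1-1}H(P_t|P_t^*)+\frac1{p_1-1}\log\int f^{p_1}\ud\mu_t^{\otimes N}.
\]
Relative entropy decreases under a Markov evolution, so $H(P_t|P_t^*)\le H(P_0|\mu_0^{\otimes N})$. This proves \eqref{eq:global}.

Finally, $NE_N(0)=N\mathcal H_N(0)+\int W_N\ud P_0+O(1)$, with $\eps=0$ in $W_N$. Lemma \ref{lem:part} extends to $\eps=0$ by Fatou's lemma, so $-2\int W_N\ud P_0\le N\mathcal H_N(0)+C$. Hence $\mathcal H_N(0)\le2E_N(0)+C/N$. The same argument works for any other positive weight in front of the energy.
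\end{proof}

\section{Proof of the Local Estimate}\label{sec:local}

We return to \eqref{eq:reg}, and $\E$ denotes expectation under its law. With $p_1'$ the conjugate exponent of $p_1$, the bound just proved gives
\begin{equation}\label{eq:transfer}
\E e^{\psi/p_1'}\le C\Big(\int e^\psi\ud\muN\Big)^{1/p_1'}\qquad\text{for every function }\psi.
\end{equation}
Let $H_k=H(\rho_k|\mu^{\otimes k})$ and $H_0=0$. The increments $H_{k+1}-H_k=\E H(\nu_k|\mu)$ are nondecreasing, by convexity and exchangeability. So $H_k/k$ is nondecreasing; the same holds for any exchangeable law. In particular $H_k\le\frac kNH_N\le Ck/N$. It therefore suffices to treat large $N$ and $k\le cN$. Lemma \ref{lem:crude} also gives
\begin{equation}\label{eq:start}
H_k\le Ck/N^2\qquad\text{for }t\le t_N.
\end{equation}
From now on $t\ge t_N$.

\subsection{A Hierarchy of Modulated Free Energies}

Define $\mathcal F_k=\E\log h_k=H_k+\E W_k$ and $I_k=\sum_{i\le k}\E|\nabla_i\log h_k|^2$.

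\begin{lemma}\label{lem:hier}
For $1\le k<N$ we have $|\mathcal F_k-H_k|\le\frac12H_k+Ck^2/N^2$ and
\[
\mathcal F_k'\le-\frac12I_k+\frac k2\,\E\|\nabla\g_\eps*(\nu_k-\mu)\|_\infty^2+C\lambda\Big(H_k+\frac{k^2}{N^2}\Big).
\]
\end{lemma}
\begin{proof}
By exchangeability,
\[
\E\,\mathcal U_k[a]=\frac{k(k-1)}{N(N-1)}\Big(\E\,\mathcal U_N[a]+\int\hat a\ud\rho_1\Big)-\frac kN\int\hat a\ud\rho_1.
\]
Lemmas \ref{lem:part} and \ref{lem:comm}, with \eqref{eq:transfer} and the case $p=1$ of \eqref{eq:bad}, give $|\E W_N|\le C$ and $|\E R_N|\le C\lambda$. By \eqref{eq:pinsker}, $|\int\hat\g_\eps\ud\rho_1|+\lambda^{-1}|\int\hat\varphi\ud\rho_1|\le C\sqrt{H_1}$. Hence
\[
|\E W_k|+\lambda^{-1}|\E R_k|\le C\frac{k^2}{N^2}+C\frac kN\sqrt{H_1}.
\]
Now use $H_1\le H_k$, Young's inequality and Lemma \ref{lem:evol}.
\end{proof}

\subsection{Estimates on the Conditional Laws}

The singularity of $K$ is critical for the Fisher information. The next proposition shows that $I_{k+1}$ nevertheless enters with an arbitrarily small coefficient. This is what removes the restriction on $\beta$. We first need a variance bound.

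\begin{lemma}\label{lem:var}
If $|\zeta|\le1$ and $1\le k\le N/2$, then $\Var\big(\int\zeta\ud\nu_k\big)\le Ck/N^2$.
\end{lemma}
\begin{proof}
Subtract a constant so that $\int\zeta\ud\mu=0$. Let $S=N^{-1/2}\sum_{i\le N}\zeta(X^i)$ and $S'=S+G$, with $G$ an independent standard Gaussian. Hoeffding's inequality and \eqref{eq:transfer} give $\E e^{cS'^2}\le C$ and $\E(\sum_{i\le k}\zeta(X^i))^2\le Ck$.

Write $\mathrm I(\cdot\,;\cdot)$ for mutual information and $Y=(X^1,\dots,X^k)$. Comparing the law of $S'$ given $X$ with that of $G$ gives $\mathrm I(S';X)\le\frac12\E S^2\le C$. Given $S'$, the vector $X$ is still exchangeable. Therefore
\[
\mathrm I(S';Y)\le\E H\big(\Law(Y|S')\,\big|\,\mu^{\otimes k}\big)\le\frac kN\E H\big(\Law(X|S')\,\big|\,\muN\big)=\frac kN\big(H_N+\mathrm I(S';X)\big)\le\frac{Ck}N.
\]
The first inequality in \eqref{eq:pinsker}, for $\Law(S'|Y)$ and $\Law(S')$, gives $\Var(\E[S|Y])\le Ck/N$. It remains to note that $\sqrt N\,\E[S|Y]=\sum_{i\le k}\zeta(X^i)+(N-k)\int\zeta\ud\nu_k$.
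\end{proof}

\begin{proposition}\label{prop:cond}
Let $\Lambda(t)=\delta^{-2/3}+N^{-1/2}\delta^{-1}$. For every $\eta>0$ there are $\sigma_\eta,C_\eta>0$ such that, whenever $1\le k+1\le\sigma_\eta N$,
\begin{equation}\label{eq:c1}
\E[\nu_k-\mu]^2\le\eta\frac{I_{k+1}}{k+1}+C_\eta\Lambda\Big(H_{k+1}-H_k+\frac{k+1}{N^2}\Big).
\end{equation}
If moreover $t\ge t_0$, then
\begin{align}
H_{k+1}-H_k+\E[\nu_k-\mu]^2&\le C\Big(\frac{I_{k+1}}{k+1}+\frac{k+1}{N^2}\Big),\label{eq:c2}\\
\E\|\nabla\g_\eps*(\nu_k-\rho_1)\|_\infty^2&\le\eta\frac{I_{k+1}}{k+1}+C_\eta\frac{k+1}{N^2},\label{eq:c3}\\
\E\|\nabla\g_\eps*(\nu_k-\mu)\|_\infty^2&\le\eta\frac{I_{k+1}}{k+1}+C_\eta\Big(\frac{k+1}{N^2}+H_1\Big).\label{eq:c4}
\end{align}
\end{proposition}
Here and below $\E[\,\cdot\,]^2$ is the expectation of the squared norm from \eqref{eq:hardy}. Note that the hypothesis forces $N\ge1/\sigma_\eta$.

\begin{proof}
\emph{Step 1: the conditional Gibbs measure.} Fix $x=(x_1,\dots,x_k)$, and write $\nu=\nu_k$ and $H=H(\nu|\mu)$. Let
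\[
U(y)=W_{k+1}(x,y)-W_k(x)=\frac1N\sum_{i\le k}\tilde\g_\eps(y,x_i)-\frac1N\hat\g_\eps(y),\qquad u=\|U\|_4.
\]
Let $q\propto\mu e^{-U}$ be a probability density and $J=\int|\nabla\log(\nu/q)|^2\ud\nu$. By exchangeability, $\E J=I_{k+1}/(k+1)$.

By \eqref{eq:gtilde}, $u\le C$. By \eqref{eq:mcd} and \eqref{eq:transfer}, $\E u^2\le C(k+1)/N^2$. The function $U$ satisfies the pointwise bounds of Lemma \ref{lem:lsi} with $\omega=\frac CN(\sum_i\delta_{x_i}+(k+1)\mu)$, a measure of mass at most $C\sigma_\eta$. Since $U\ge-C$ and $\int U\ud\mu=0$, we have $|q-\mu|\le C\mu(|U|+u)$. Hence
\begin{equation}\label{eq:q}
[q-\mu]+\|q-\mu\|_1\le Cu,\qquad H\le2H(\nu|q)+\log\int\frac{q^2}\mu\le2H(\nu|q)+Cu^2.
\end{equation}
For $t\ge t_0$, Lemma \ref{lem:lsi} now gives \eqref{eq:c2}.

\emph{Step 2: a deterministic inequality.} Let $m=\nu-q$. Then
\[
\nabla m=\nu\nabla\log(\nu/q)+m\nabla\log\mu-m\nabla U.
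\]
Let $0<\ell\le1/2$ and $\theta=\theta_\ell(\cdot-z)$. By \eqref{eq:L}, $\int\theta^2e^{L/2}\ud\mu\le C\ell$. The Gibbs inequality and the bound $e^{\theta^2s}\le1+\theta^2e^s$ give
\[
\int\theta^2\ud\nu\le\frac{H+C}{\log(1/\ell)},\qquad\int\theta^2L\ud(\nu+\mu)\le C(H+\ell).
\]
Since $\int(\sqrt\nu-\sqrt\mu)^2\le H$, the Cauchy--Schwarz inequality yields
\[
\int\theta|m|\sqrt L\le C(\sqrt H+u)\sqrt{H+\ell}.
\]
Also $\int|m||\nabla U|\le C\sigma_\eta[m]$. Inserting these bounds and Proposition \ref{prop:log} in \eqref{eq:hardy}, we get
\begin{equation}\label{eq:det}
[m]_\ell^2\le C\frac{1+H}{\log(1/\ell)}J+\frac C\delta(H+\ell)(H+u^2)+C\sigma_\eta^2[m]^2.
\end{equation}
We have $[m]\le[m]_\ell+C\ell^{-1}(\sqrt H+u)$, so the last term can be absorbed. Choose $\ell=\delta^{1/3}e^{-M(1+H)}$ with $M\ge1$. With \eqref{eq:q}, this gives
\begin{equation}\label{eq:det2}
[\nu-\mu]^2\le\frac CMJ+Ce^{2M(1+H)}\Big(\delta^{-2/3}+\frac H\delta\Big)(H+u^2).
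\end{equation}

\emph{Step 3: $H$ is small with overwhelming probability.} The entropy of the conditional law of the remaining $N-k$ particles is at least $(N-k)H$. It equals the conditional expectation of $\log(f_N/f_k)$. Hence, for $2s=\min(p_1-1,1)$,
\[
\E e^{s(N-k)H}\le\E(f_N/f_k)^s\le\big(\E f_N^{2s}\big)^{1/2}\big(\E f_k^{-2s}\big)^{1/2}\le C.
\]
Let $\mathcal B=\{H>N^{-1/2}\}$. For $N$ large depending on $M$, the last term of \eqref{eq:det2} has expectation over $\mathcal B$ at most $C_MN^6e^{-c\sqrt N}\le C_MN^{-2}$. Off $\mathcal B$ it is at most $C_M\Lambda(H+u^2)$. Taking $M$ large proves \eqref{eq:c1}.

\emph{Step 4: large times.} Let $t\ge t_0$ and let $\ell$ be deterministic. Lemma \ref{lem:lsi} and \eqref{eq:q} give $[m]^2\le CJ$ and $H\le C(J+u^2)$. Off $\mathcal B$, the inequality \eqref{eq:det} thus gives
\[
[\nu-\mu]_\ell^2\le C\Big(\frac1{\log(1/\ell)}+\ell+N^{-1/2}+\sigma_\eta^2\Big)J+Cu^2.
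\]
On $\mathcal B$ we use \eqref{eq:det2} and Step 3. So, for any prescribed $\eta'>0$, suitable choices of $\ell$, $M$ and $\sigma_\eta$ give $\ell\ge\eps$ and
\[
\E[\nu-\mu]_\ell^2\le\eta'\E J+C_{\eta'}\frac{k+1}{N^2}.
\]
Since $\rho_1=\E\nu$, Jensen's inequality gives the same bound for $[\rho_1-\mu]_\ell^2$.

Now $|\nabla(\g_\eps-\g_\ell)(x)|\le C\ell^2/(|x|(\ell^2+|x|^2))$, so this part of the kernel is controlled by $[\,\cdot\,]_\ell$. For the other part, Fourier inversion, Minkowski's inequality and Lemma \ref{lem:var} for sines and cosines give
\[
\E\|\nabla\g_\ell*(\nu-\rho_1)\|_\infty^2\le C_\ell\,k/N^2.
\]
Finally $\|\nabla\g_\ell*(\rho_1-\mu)\|_\infty^2\le C_\ell H_1$. Taking $\eta'$ to be a small multiple of $\eta$ proves \eqref{eq:c3} and \eqref{eq:c4}.
\end{proof}

The term $H_1$ in \eqref{eq:c4} has a large coefficient. We control it through the one-particle free energy $\mathcal G=\mathcal G_\eps(\rho_1|\mu)$.

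\begin{lemma}\label{lem:one}
We have $H_1\le\mathcal G\le CH_1$. After increasing $t_0$, for every $\eta>0$ and all $N$ large depending on $\eta$,
\[
\mathcal G'\le-c\,\mathcal G+\eta I_2+C_\eta N^{-2}\qquad(t\ge t_0).
\]
\end{lemma}
\begin{proof}
Up to a constant, $\Phi=\g_\eps*(\rho_1-\mu)$ equals $\int\tilde\g_\eps(\cdot,y)\ud(\rho_1-\mu)(y)$. Its oscillation is at most $C\sqrt{H_1}\le C$, by \eqref{eq:gtilde} and \eqref{eq:pinsker}. This gives the first claim.

Let $\Psi=\log(\rho_1/\mu)+\Phi$. Equation \eqref{eq:bbgky} for $k=1$ reads
\[
\partial_t\rho_1=\udiv\big(\rho_1(w+\nabla\Psi+\mathsf e)\big),\qquad\mathsf e=\nabla\g_\eps*(\nu_1-\rho_1)-\frac1N\nabla\g_\eps*\nu_1,
\]
where $\mathsf e$ is evaluated at $x_1$. Transporting both $\rho_1$ and $\mu$ by the same field preserves $H_1$, so
\[
\mathcal G'=-\int\nabla\Psi\cdot(\nabla\Psi+\mathsf e)\ud\rho_1+\frac12\iint\varphi\ud(\rho_1-\mu)^{\otimes2}.
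\]
For $t\ge1$ we have $|\varphi|\le C\lambda\sqrt{L(x)L(y)}$, so the last term is at most $C\lambda H_1$ by \eqref{eq:pinsker}. Lemma \ref{lem:lsi} with $U=0$ and Lemma \ref{lem:sandwich} give $\int|\nabla\Psi|^2\ud\rho_1\ge c\,\mathcal G$. By \eqref{eq:c2} and \eqref{eq:c3}, $\int|\mathsf e|^2\ud\rho_1\le\eta I_2+C_\eta N^{-2}$ for large $N$. Use Young's inequality, and take $t_0$ large enough to absorb $C\lambda H_1$.
\end{proof}

\subsection{Closing the Hierarchy}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:local}]
Fix $\eta$ small enough that the coefficient of $I_{j+1}$ is at most $2^{-7}$ when \eqref{eq:c1} or \eqref{eq:c4} is inserted in Lemma \ref{lem:hier} at level $j$. For \eqref{eq:c1} we use $\|\nabla\g_\eps*m\|_\infty\le C[m]$. Let $n=\lfloor\sigma_\eta N\rfloor$ and $1\le k\le n/2$.

\emph{The top level.} Let $\mathcal D=\frac1N\int|\nabla\rho_N|^2/\rho_N$. The drift of \eqref{eq:reg} has divergence at least $-CN$, so $\frac{\ud}{\ud t}\int\rho_N\log\rho_N\le-N\mathcal D+CN$. Also $|\int\rho_N\log\rho_N|\le CN$, because $H_N\le C$ and $\E L(X^1)\le C$. Hence
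\begin{equation}\label{eq:D}
\int_s^{s+1}\mathcal D\ud t\le C\qquad\text{for all }s>0.
\end{equation}
By \eqref{eq:hardy} and convexity of the Fisher information, $\E[\nu_n]^2\le\E\int|\nabla\nu_n|^2/\nu_n\le\mathcal D$. At level $n$ we will only use the resulting bound $\E\|\nabla\g_\eps*(\nu_n-\mu)\|_\infty^2\le C(1+\mathcal D)$.

\emph{The weighted sum.} Set
\[
\omega_j=\frac{k^4}{(j+k)^5},\qquad\mathcal S=\sum_{j=1}^n\omega_j\Big(\mathcal F_j+C_2\frac{j^2}{N^2}\Big).
\]
By Lemma \ref{lem:hier}, we can choose $C_2$ so that $\mathcal S$ is comparable to $\sum_j\omega_j(H_j+j^2/N^2)$. The weights satisfy
\[
\omega_j\le32\,\omega_{j+1},\qquad\sum_jj\omega_j\le Ck,\qquad\sum_jj^2\omega_j\le Ck^2,\qquad n\omega_n\le C\frac{k^4}{N^4},\qquad\sum_{j=k}^{2k}\omega_j\ge c.
\]
The last property gives $H_k\le C\mathcal S$. The first shows that the terms $2^{-7}\omega_jI_{j+1}$ are absorbed by half of the dissipation at level $j+1$.

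\emph{Bounded times.} Summation by parts and $(j-1)\omega_{j-1}-j\omega_j\le Cj\,\omega_j/(j+k)\le C\omega_j$ give
\[
\sum_{j<n}j\omega_j(H_{j+1}-H_j)\le C\mathcal S+Cn\omega_nH_n\le C\Big(\mathcal S+\frac{k^2}{N^2}\Big).
\]
Lemma \ref{lem:hier} and \eqref{eq:c1} therefore yield
\[
\mathcal S'\le C(\Lambda+\lambda)\Big(\mathcal S+\frac{k^2}{N^2}\Big)+C\frac{k^2}{N^2}(1+\mathcal D).
\]
For any fixed $t_0$, the integral of $\Lambda+\lambda+\mathcal D$ over $[t_N,t_0]$ is bounded uniformly in $N$. By \eqref{eq:start} and Gr\"onwall's lemma, $\mathcal S\le Ck^2/N^2$ on this interval.

\emph{Large times.} For $t\ge t_0$ and $j\le n$, the estimate \eqref{eq:c2} gives
\begin{equation}\label{eq:deflsi}
H_j\le j(H_j-H_{j-1})\le C\Big(I_j+\frac{j^2}{N^2}\Big).
\end{equation}
Increase $t_0$ so that the term $C\lambda H_j$ in Lemma \ref{lem:hier} is at most $\frac18I_j+Cj^2/N^2$. Using \eqref{eq:c4}, we obtain
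\begin{equation}\label{eq:long}
\mathcal S'\le-\frac18\sum_{j\le n}\omega_jI_j+C_3kH_1+C\frac{k^2}{N^2}(1+\mathcal D).
\end{equation}
First take $k=1$. Add $M$ times the inequality of Lemma \ref{lem:one}, where $M$ is large enough to absorb $C_3H_1$. Then choose the parameter $\eta$ of that lemma to be at most $\omega_2/(16M)$. This only requires $N$ to be large, and leaves $n$ and $C_3$ unchanged. With \eqref{eq:deflsi},
\[
(\mathcal S+M\mathcal G)'\le-c(\mathcal S+M\mathcal G)+CN^{-2}(1+\mathcal D).
\]
At time $t_0$ we have $\mathcal S+M\mathcal G\le CN^{-2}$. By \eqref{eq:D} this bound persists, so $H_1\le CN^{-2}$ for all $t$.

For general $k$, \eqref{eq:long} and \eqref{eq:deflsi} now give $\mathcal S'\le-c\mathcal S+Ck^2N^{-2}(1+\mathcal D)$. Hence $H_k\le C\mathcal S\le Ck^2/N^2$ for all $t$. Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{The Lower Bound}\label{sec:lower}

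We return to the original variables and to \eqref{eq:sde}. Translate so that $\bar\rho_0$ has mean zero, which changes $C_0$ by a controlled amount. Since $K$ is odd and $x\cdot K(x)=1/2\pi$, the density $\bar\rho_t$ remains centered and
\[
m_t:=\int|x|^2\ud\bar\rho_t=m_0+\frac{4t}\beta+\frac t{2\pi}.
\]
For the same reasons, It\^o's formula gives
\[
\E|X^1_t|^2=m_t-\frac t{2\pi N},\qquad\E\Big|\sum_{i\le N}X^i_t\Big|^2=N\Big(m_t-\frac t{2\pi}\Big).
\]
By exchangeability, $\E[X^1_t\cdot X^2_t]=-t/(2\pi N)$. For $\psi=|x_1+\dots+x_k|^2/(k(1+t))$ we deduce the identity
\[
\int\psi\ud\bar\rho_t^{\otimes k}-\int\psi\ud\rho_{N,k}(t)=\frac1{2\pi}\,\frac t{1+t}\,\frac kN.
\]
The moment bounds of Section \ref{sec:apriori} give $\int\psi^2\ud\bar\rho_t^{\otimes k}\le C$. Since $\psi\ge0$, we have $e^{-s\psi}\le1-s\psi+s^2\psi^2/2$ for $s>0$. The Gibbs inequality then yields
\[
H\big(\rho_{N,k}(t)\,\big|\,\bar\rho_t^{\otimes k}\big)\ge\frac s{2\pi}\,\frac t{1+t}\,\frac kN-Cs^2.
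\]
Optimizing in $s$ proves the lower bound in \eqref{eq:local}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:ham}}

Let $\ud Z_s=a(Z_s)\ud s+\sqrt2\ud B_s$ with $Z_0=x$, where all coefficients are evaluated at time $t-s$. The Feynman--Kac formula gives $u_t(x)=\E Y$, with
\[
Y=u_{t-\delta}(Z_\delta)\exp\int_0^\delta\psi(Z_s)\ud s\le e^MA.
\]
For $z\in\R^d$, the path $Z^z_s=Z_s+(1-s/\delta)z$ starts at $x+z$ and ends at $Z_\delta$. It solves the same equation with $\ud B$ replaced by $\ud B-\vartheta^z\ud s$, where $\sqrt2\,\vartheta^z=a(Z^z)-a(Z)+z/\delta$. By Girsanov's theorem,
\[
u_t(x+z)=\E\big[Ye^{\Xi(z)}\big],\qquad\Xi(z)=\int_0^\delta\Big(\psi(Z^z)-\psi(Z)-\frac12|\vartheta^z|^2\Big)\ud s+\int_0^\delta\vartheta^z\cdot\ud B.
\]
We have $\vartheta^0=0$ and $\Xi(0)=0$. For $j=1,2$, each entry of $\delta^{j/2}\nabla^j\Xi(0)$ is the sum of a bounded variable and a stochastic integral with bounded quadratic variation. Hence
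\[
\xi=\delta\big(|\nabla\Xi(0)|^2+|\nabla^2\Xi(0)|\big)
\]
satisfies $\E e^{c\xi}\le C$, with constants depending on $M$ and $d$. By \eqref{eq:tilt}, $\E[Y\xi]\le Cu_t\log(A/u_t)$. Differentiation at $z=0$ gives $|\nabla u_t|^2\le\delta^{-1}\E Y\,\E[Y\xi]$ and $|\nabla^2u_t|\le\delta^{-1}\E[Y\xi]$.\qed

\subsection{Proof of Lemma \ref{lem:crude}}

Let $P$ be the law of \eqref{eq:reg} on paths up to time $t$, and let $\bar P$ be the law obtained by deleting $\nabla W_N$. The marginal of $\bar P$ at time $s$ is $\mu_s^{\otimes N}$. By Jensen's inequality, $\int f_N^{1+\gamma}\ud\muN\le\E(\ud P/\ud\bar P)^\gamma$ at every time $s\le t$. So we may assume $t_N\le t\le1$. For $\gamma\le1/2$, Girsanov's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:girs}
\E\Big(\frac{\ud P}{\ud\bar P}\Big)^\gamma\le\Big(\E\exp\Big(\gamma\int_0^t|\nabla W_N|^2\ud s\Big)\Big)^{1/2}.
\end{equation}
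Let $\ell=t^{1/3}\ge\eps$, and consider the short-range energy
\[
\mathcal E=\frac1N\sum_{i<j}(\g_\eps-\g_\ell)(x_i-x_j)\ge0.
\]
We have $|\nabla_iW_N-\nabla_i\mathcal E|\le C/\ell$, $\Delta\mathcal E\le CN/\ell^2$ and $|\sum_ix_i\cdot\nabla_i\mathcal E|\le CN$. It\^o's formula gives
\[
\frac12\int_0^t|\nabla\mathcal E|^2\ud s\le\mathcal E(X_0)+\frac{CNt}{\ell^2}+\mathcal M_t,
\]
where $\mathcal M$ is a martingale with $\langle\mathcal M\rangle_t=2\int_0^t|\nabla\mathcal E|^2\ud s$. For $0<\alpha\le1/4$, the process $\exp(\alpha\mathcal M-\frac\alpha8\langle\mathcal M\rangle)$ is a supermartingale. Hence
\[
\E\exp\Big(\frac\alpha4\int_0^t|\nabla\mathcal E|^2\ud s\Big)\le e^{CNt/\ell^2}\,\E e^{\alpha\mathcal E(X_0)}.
\]
If also $\alpha\beta\le2\pi$, then $e^{\alpha(\g_\eps-\g_\ell)(x)}\le1+\ell/|x|$. Integrating the particles one at a time and using Jensen's inequality, we get
\[
\E e^{\alpha\mathcal E(X_0)}\le(1+\ell[\mu_0])^N\le e^{CN\ell}.
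\]
Since $t/\ell^2=\ell=t^{1/3}$, the lemma follows from \eqref{eq:girs} with $\gamma=\alpha/8$.\qed

\end{document}
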